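# Conservation of energy for weak solutions of the Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper deals with weak solutions of the three-dimensional Vlasov–Poisson system that have bounded kinetic energy and possibly no higher moment. We prove that every bounded solution of this kind conserves the total energy, in the whole space and on the torus, for both signs of the interaction. The result extends to renormalized solutions in $L^2$ in the whole space and in $L^3$ on the torus. Next, we show that these solutions propagate moment gauge functionals. In particular, bounded solutions propagate the velocity moments of every order $k\ge 2$, also in a bounded nonuniform magnetic field. Finally, we obtain a uniqueness theorem whose additional assumptions concern only the initial datum.

*MSC:* 35Q83, 35D30, 35A02, 82D10.

## 1. Introduction

We consider the Vlasov–Poisson system in dimension three. It is a nonlocal continuity equation for the distribution of a large number of identical particles in the phase space. Each particle is accelerated by the Coulomb or Newtonian field of the others and, possibly, by an external force. The system is a basic model of plasma physics and stellar dynamics.

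Global weak solutions exist for bounded initial data with finite mass and kinetic energy [3], and for wider classes of data [8, 10]. Their construction yields only an inequality for the total energy. Whether weak solutions conserve the energy is a long-standing question, recorded as open, for instance, in [1]. The obstacle is the work of the field. For a bounded solution, the standard estimates put the field in $L^{15/4}$ and the current in $L^{5/4}$. This does not make their product integrable.

We obtain four results.

1. The work of the field converges absolutely (Theorem 4.1), and the energy is conserved (Theorem 5.1). This holds for every distributional solution that is bounded in $L^1\cap L^3$ and has bounded kinetic energy. In the whole space, it also holds for renormalized solutions in $L^1\cap L^2$.
2. Every such solution propagates every moment gauge functional, with a linear estimate (Theorem 6.1). For bounded data, this covers the moments of all orders $k\geq2$, in both geometries and under any external force of sublinear growth that is divergence-free in the velocity.
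3. No energy is lost in limits of solutions whose initial data converge strongly (Theorem 6.3).
4. In the whole space, a logarithmic moment beyond the energy bounds the velocity increments of almost all particles by one constant. Together with pointwise decay of the datum, this gives uniqueness among all solutions (Section 7).

Solutions less integrable than in item 1 are not covered. For them, we do not settle the question.

Let us compare this with earlier work. Classical solutions were constructed by Pfaffelmoser [16] and Schaeffer [18]. For bounded data in the whole space, Lions and Perthame [11] constructed weak solutions that propagate moments of order $k>3$, and Pallard [15] reached $k>2$. On the torus, Pallard required $k>14/3$, and Chen and Chen [6] lowered this to $k>3$. Moments in a spatially uniform magnetic field were treated by Rege [17]. Nonuniform magnetic fields were treated in [5] in dimension two, and in dimension three for a screened interaction. Wu and Zhang [19] proved conservation of energy under additional regularity, and obtained an energy-conserving solution for data with a moment of order $k>9/4$. To our knowledge, the following cases were open: conservation of energy without a higher moment, the range $2<k\le3$ on the torus, and moments for the unscreened three-dimensional system in a nonuniform magnetic field.

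Our results on moments and compactness use an idea of Averboukh and Kolpakova [4]. In a doubling of variables argument in the space of probability measures, they use the functional $\int a^2g(a)\,dm$. Here $a$ is a regularized norm, and the gauge $g$ satisfies $rg'\le g$ and is adapted to a given measure. This choice gives compactness without any moment beyond the second. Moreover, the derivative of the functional along a vector field of sublinear growth is bounded by the functional itself. Weights of de la Vallée Poussin type are also classical in kinetic theory; see, e.g., [14].

The Coulomb field of a weak solution need not have sublinear growth. We show that it nevertheless obeys the same kind of inequality after integration in time (Lemma 4.3). Truncated weights in this inequality give the conservation of energy, while the adapted gauge gives compactness.

The proof borrows two further ideas. Splitting encounters into near and far ones, with a radius that depends on the velocities, goes back to [15, 16, 18]. Our multiplier is a variant of the one in the kinetic moment lemma [12], applied to pairs of particles as in the interaction Morawetz inequality [7]. In contrast to [15, 16, 18], we need no uniform bound on the deflection of trajectories. The accelerations enter linearly and are absorbed after averaging over both particles. In addition, we treat the value of the solution as one more coordinate of a particle, which allows unbounded solutions.

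Section 2 contains the notation. Section 3 defines the solutions and gives their particle representation. The main estimate is derived in Section 4. Sections 5, 6 and 7 are devoted to the energy, the moments and uniqueness respectively. Section 8 presents an example. Auxiliary statements are proved in the appendices.

## 2. Preliminaries

The position space $\mathbb X$ is either $\mathbb R^3$ or $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. For $x\in\mathbb X$, we write $|x|$ for the distance from $x$ to the origin. We put $\Omega\triangleq\mathbb X\times\mathbb R^3$ and $\langle v\rangle\triangleq(1+|v|^2)^{1/2}$. To treat both geometries together, we set
$$
(p,\sigma,\iota)\triangleq\begin{cases}(2,2,0),&\mathbb X=\mathbb R^3,\\ (3,1,1),&\mathbb X=\mathbb T^3.\end{cases}
$$
In both cases, $\sigma(p-1)=2$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

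For every $b\in(0,\infty]$,
$$
\int_{\{x\in\mathbb X:\,|x|<b\}}|x|^{-2}dx\le4\pi b. \tag{2.1}
$$
If $\varphi\ge0$ is radial and nonincreasing on $\mathbb R^3$, then the Hardy–Littlewood rearrangement inequality gives
$$
\int\varphi(w)|v-w|^{-2}dw\le\int\varphi(w)|w|^{-2}dw,\qquad v\in\mathbb R^3. \tag{2.2}
$$

**Definition 2.1.** A *gauge of index* $L\geq 0$ is a $C^1$ function $g:[1,\infty)\to(0,\infty)$ such that $0\le rg'(r)\le Lg(r)$.

If $g$ is a gauge of index $L$, then $r\mapsto rg(r)$ is a gauge of index $L+1$. The functions $g/(1+g/n)$, $n\in\mathbb N$, are bounded gauges of index $L$ that increase to $g$.

The next lemma is the gauge lemma of [4, Section 5], stated for a family of measures. Its proof is in Appendix C.

**Lemma 2.2.** *Let $\{m_n\}$ be probabilities on $[1,\infty)$ such that $\sup_n\int_{r>R}r^2m_n(dr)\to0$ as $R\to\infty$. Then there is a gauge $g$ of index $1$ such that $g(r)\to\infty$ as $r\to\infty$ and $\sup_n\int r^2g(r)\,m_n(dr)<\infty$.*

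We also recall the superposition principle (see [2, Section 3]).

**Proposition 2.3.** *Let $\{\mu_t\}_{t\in[0,T]}$ be a narrowly continuous family of probabilities on $\mathbb R^N$. Assume that $\partial_t\mu_t+\operatorname{div}(Z\mu_t)=0$ in the sense of distributions for a Borel vector field $Z$ with*
$$
\int_0^T\!\!\int\frac{|Z(t,z)|}{1+|z|}\,\mu_t(dz)\,dt<\infty .
$$
*Then there is a random absolutely continuous curve $z_t$ such that, almost surely, $\dot z_t=Z(t,z_t)$ for a.e. $t$, and $z_t$ has the law $\mu_t$ for every $t$.*

The statement remains true when some coordinates range over $\mathbb T^3$, as one sees by embedding the torus into $\mathbb R^6$.

## 3. Statement of the problem

We study the system
$$
\partial_tf+v\cdot\nabla_xf+(E+F)\cdot\nabla_vf=0,\qquad E(t,\cdot)=-\nabla G*\rho_t,\qquad\rho_t=\int f_t\,dv \tag{3.1}
$$
on $[0,T]\times\Omega$ under the following conditions.

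**Hypothesis 3.1.** The kernel $G$ is $\gamma$ times the Green function of $-\Delta$, where $\gamma\in\mathbb R$. Thus $G=\gamma/(4\pi|x|)$ on $\mathbb R^3$, while $-\Delta G=\gamma(\delta_0-1)$ and $\int G=0$ on $\mathbb T^3$.

**Hypothesis 3.2.** The external force $F(t,x,v)$ is Borel, $\operatorname{div}_vF=0$, and $|F(t,x,v)|\le C_F\langle v\rangle$.

The kernel $G$ is even and smooth away from the origin, with $|G|\le C|x|^{-1}$ and $|\nabla G|\le C|x|^{-2}$. Hypothesis 3.2 admits $F=v\times B(t,x)$ for any bounded magnetic field $B$. We put
$$
\overline E(t,x)\triangleq\int_{\mathbb X}\frac{\rho_t(y)}{|x-y|^2}\,dy ,
$$
and we set $E=0$ at the points where $\overline E=\infty$. Then $|E|\le C\overline E$ everywhere.

For a function $f_t\ge0$ on $\Omega$, the role of the regularized norm is played by
$$
a_t(x,v)\triangleq\big(1+|v|^2+f_t(x,v)^{p-1}\big)^{1/2}.
$$
By the choice of $\sigma$,
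$$
\langle v\rangle\le a_t,\qquad f_t\le a_t^{\sigma}\le a_t^2. \tag{3.2}
$$

**Definition 3.3.** A nonnegative function $f\in C([0,T];L^1_{\rm loc}(\Omega))$ is called a *solution* of (3.1) if

* there is a constant $A$ such that $\int_\Omega a_t^2f_t=\int_\Omega(\langle v\rangle^2f_t+f_t^p)\le A$ for all $t\in[0,T]$;
* for every $\psi\in C_c^1((0,\infty))$, extended by $\psi(0)=0$, one has, in the sense of distributions on $(0,T)\times\Omega$,
$$
\partial_t\psi(f)+\operatorname{div}_x\big(v\,\psi(f)\big)+\operatorname{div}_v\big((E+F)\psi(f)\big)=0. \tag{3.3}
$$

Thus, we work with renormalized solutions. By the DiPerna–Lions theory, this class contains the usual weak solutions, in particular the bounded ones (see Appendix A).

**Proposition 3.4.** *Assume that $F\in L^1(0,T;W^{1,3/2}_{\rm loc}(\Omega))$. Let $f\ge0$ solve (3.1) in the sense of distributions, with $f\in L^\infty(0,T;L^3)$ and $\langle v\rangle^2f\in L^\infty(0,T;L^1)$. Then, after a modification on a null set of times, $f$ is a solution in the sense of Definition 3.3.*

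The total energy is
$$
\mathcal H(f_t)\triangleq\frac12\int_\Omega|v|^2f_t\,dx\,dv+\frac12\iint G(x-y)\rho_t(x)\rho_t(y)\,dx\,dy .
$$

From now on, $f$ is a solution. Unless stated otherwise, $C$ denotes constants that depend only on $\gamma$, $C_F$, $A$ and $T$. Constants $C_L$ may also depend on the index $L$ of a gauge, but not on the gauge itself.

### 3.1. Estimates at a fixed time

**Lemma 3.5.** *For every $t\in[0,T]$ and $\varepsilon\in(0,1]$,*
$$
\|\rho_t\|_{L^{7/5}}\le C,\qquad\int_\Omega\frac{\overline E}{a_t}\,f_t\le C,\qquad\iint_{|x-y|<\varepsilon}\frac{\rho_t(x)\rho_t(y)}{|x-y|}\,dx\,dy\le C\varepsilon^{5/7}.
$$
*In particular, $\mathcal H(f_t)$ is finite.*

*Proof.* Put $e(x)\triangleq\int a_t^2f_t\,dv$ and $\rho^{(j)}(x)\triangleq\int a_t^{-j}f_t\,dv$ for $j=0,1$. We split the last integral at $a_t=R$. By (3.2),
$$
\rho^{(j)}\le\tfrac{4\pi}{3}R^{5-j}+R^{-2-j}e .
$$
The choice $R=e^{1/7}$ gives $\rho^{(j)}\le Ce^{(5-j)/7}$. Since $\|e\|_{L^1}\le A$, the function $\rho_t=\rho^{(0)}$ is bounded in $L^{7/5}$, and $\rho^{(1)}$ is bounded in $L^{7/4}$.

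The function $|x|^{-2}\mathbf 1_{|x|<1}$ lies in $L^{7/5}$, and $\frac57+\frac57+\frac47=2$. Hence, Young's inequality bounds the part of $\iint|x-y|^{-2}\rho^{(1)}(x)\rho_t(y)$ where $|x-y|<1$. The remaining part is at most $A^2$. The third estimate follows in the same way from $\big\||x|^{-1}\mathbf 1_{|x|<\varepsilon}\big\|_{L^{7/4}}\le C\varepsilon^{5/7}$. ∎

### 3.2. Particle representation

**Proposition 3.6.** *The mass $M=\int_\Omega f_t$ does not depend on $t$. If $M=1$, then there exist a random absolutely continuous curve $(X_t,V_t)$ in $\Omega$ and a random variable $\Lambda>0$ such that*

1. *almost surely, $\dot X_t=V_t$ and $\dot V_t=E(t,X_t)+F(t,X_t,V_t)$ for a.e. $t$;*
2. *for every $t$, the pair $(X_t,V_t)$ has the density $f_t$, and $f_t(X_t,V_t)=\Lambda^\sigma$ almost surely.*

This is proved in Appendix B. In what follows, $M=1$. This loses no generality: if $M>0$, then $f/M$ is a solution for the coupling constant $M\gamma$.

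Put
$$
Q_t\triangleq(1+|V_t|^2+\Lambda^2)^{1/2}.
$$
For every $t$, we have $Q_t=a_t(X_t,V_t)$ almost surely. Under the expectation sign $\mathbb E$, we often omit the time argument and write $\overline E$ for $\overline E(t,X_t)$. The hypotheses and Lemma 3.5 give, for a.e. $t$,
$$
|\dot Q|\le|\dot V|\le C(\overline E+Q),\qquad\mathbb E\big[Q^{-1}|\dot V|\big]\le C. \tag{3.4}
$$
Moreover, $\mathbb E\,Q_t^2\le A$ for all $t$. We denote by $(Y_t,W_t,P_t)$ an independent copy of the process $(X_t,V_t,Q_t)$.

## 4. The work of the field

**Theorem 4.1.** *Every solution satisfies*
$$
\int_0^T\!\!\int_\Omega a_t\,\overline E\,f_t\,dx\,dv\,dt\le C .
$$
*In particular, $|v||E|f\in L^1((0,T)\times\Omega)$.*

The proof rests on two lemmas. The first one is deterministic and concerns the relative motion of two particles.

**Lemma 4.2.** *Let $\xi:[0,t]\to\mathbb X$ be a $C^1$ curve whose velocity $u=\dot\xi$ is absolutely continuous. Let $\alpha,\beta>0$ and $\omega\ge0$ be absolutely continuous functions on $[0,t]$. Put $b\triangleq\alpha|u|^{-2}+\beta\in(0,\infty]$. Then, with an absolute constant $C$,*
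$$
\begin{aligned}
\int_0^t\frac{\omega\,\mathbf 1_{|\xi|\ge b}}{|\xi|^2}\,ds\le{}&C\Big(\frac{\omega}{\sqrt{\alpha\beta}}(0)+\frac{\omega}{\sqrt{\alpha\beta}}(t)\Big)+C\iota\int_0^t\omega\Big(1+\frac1\beta\Big)ds\\
&+C\int_0^t\bigg[\frac{\omega|\dot u|}{\alpha}+\frac1{\sqrt{\alpha\beta}}\Big(|\dot\omega|+\omega\frac{|\dot\alpha|}\alpha+\omega\frac{|\dot\beta|}\beta\Big)\bigg]ds .
\end{aligned}
$$

*Proof.* We first regard $\xi,u\in\mathbb R^3$ and $\alpha,\beta>0$ as independent variables. Put $c\triangleq\alpha+\beta|u|^2$ and
$$
\Phi\triangleq\frac{|u|^2\,\xi\cdot u}{c\,(c+|u|^2|\xi|)} .
$$
This function is $C^1$ in all variables. For $u\ne0$, we have $c=b|u|^2$ and $\Phi=\dfrac{\xi\cdot u}{c\,(b+|\xi|)}$. Therefore,
$$
u\cdot\nabla_\xi\Phi\ge\frac{|u|^2}{c}\Big(\frac1{b+|\xi|}-\frac{|\xi|}{(b+|\xi|)^2}\Big)=\frac1{(b+|\xi|)^2}\ge\frac{\mathbf 1_{|\xi|\ge b}}{4|\xi|^2}. \tag{4.1}
$$
For $u=0$, the first and the last expressions in (4.1) vanish.

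Next, we claim that
$$
|\Phi|\le\frac{|u|}c\le\frac1{\sqrt{\alpha\beta}},\qquad|\nabla_u\Phi|\le\frac5\alpha,\qquad|\alpha\partial_\alpha\Phi|\le2|\Phi|,\qquad|\beta\partial_\beta\Phi|\le2|\Phi|. \tag{4.2}
$$
Only the bound on $\nabla_u\Phi$ needs a comment. For $\xi,u\neq0$, write
$$
\Phi=\frac{\xi\cdot u}{|\xi|}\,\frac\theta c,\qquad\theta\triangleq\frac{|u|^2|\xi|}{\alpha+|u|^2(\beta+|\xi|)}\in(0,1).
$$
Both $|\nabla_u\ln c|$ and $|\nabla_u\ln\theta|$ are at most $2/|u|$. Hence $|\nabla_u\Phi|\le5/c\le 5/\alpha$.

If $\mathbb X=\mathbb R^3$, put $\widetilde\Phi\triangleq\Phi$. If $\mathbb X=\mathbb T^3$, put $\widetilde\Phi\triangleq\chi(5|\xi|)\Phi$, which is a $C^1$ function of $\xi\in\mathbb T^3$. We have $|u||\Phi|\le|u|^2/c\le1/\beta$, and $|\xi|^{-2}\le25$ wherever $\chi(5|\xi|)\neq1$. Thus, in both cases, (4.1) gives
$$
\frac{\mathbf 1_{|\xi|\ge b}}{|\xi|^2}\le4\,u\cdot\nabla_\xi\widetilde\Phi+C\iota\Big(1+\frac1\beta\Big).
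$$
Along the given curves, $\omega\widetilde\Phi$ is absolutely continuous, and
$$
\omega\,u\cdot\nabla_\xi\widetilde\Phi=\frac d{ds}(\omega\widetilde\Phi)-\dot\omega\,\widetilde\Phi-\omega\big(\dot u\cdot\nabla_u\widetilde\Phi+\dot\alpha\,\partial_\alpha\widetilde\Phi+\dot\beta\,\partial_\beta\widetilde\Phi\big).
$$
It remains to integrate over $[0,t]$ and to apply (4.2). ∎

The second lemma replaces the sublinear growth condition used in [4]. Its terms are allowed to be infinite.

**Lemma 4.3.** *Let $h$ be a gauge of index $L$, and let $K\ge1$, $\delta\in\{0,1\}$, $t\in[0,T]$. Then*
$$
\begin{aligned}
\int_0^t\mathbb E\big[h(Q)\overline E\big]ds\le{}&C_LK\int_0^t\mathbb E\big[Q^{1+\delta}h(Q)\big]ds+\frac{C_L}K\,\mathbb E\big[Q_0h(Q_0)+Q_th(Q_t)\big]\\
&+\frac{C_L}K\int_0^t\mathbb E\Big[Q^{-\delta}h(Q)\big(|\dot V|+P^2|\dot W|\,\mathbf 1_{P\le2Q}\big)\Big]ds ,
\end{aligned} \tag{4.3}
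$$
*where $C_L$ does not depend on $K$.*

*Proof.* Put $\xi\triangleq X-Y$, $u\triangleq V-W$, and
$$
\omega\triangleq h(Q)\chi(P/Q),\qquad\alpha\triangleq KQ^\delta P^{-2},\qquad\beta\triangleq KQ^\delta P^{-2-\sigma},\qquad b\triangleq\alpha|u|^{-2}+\beta .
$$
We proceed in three steps.

*Step 1: exchange of the particles.* By independence, $\mathbb E[h(Q)\overline E]=\mathbb E[h(Q)|\xi|^{-2}]$. On the event $P>Q$, we have $h(Q)\le h(P)$. Exchanging the two copies on this event, we obtain
$$
\mathbb E\big[h(Q)\overline E\big]\le2\,\mathbb E\big[h(Q)\mathbf 1_{P\le Q}|\xi|^{-2}\big]\le2\,\mathbb E\big[\omega|\xi|^{-2}\big]. \tag{4.4}
$$

*Step 2: near encounters.* Fix a time and condition on $(X,V,Q)$. Let $R=2^j$, $j\geq0$. By (3.2), the law of $(Y,W)$ restricted to the event $R\le P<2R$ has a density not exceeding $(2R)^\sigma\mathbf 1_{|w|\le2R}$. On this event,
$$
b\le KQ^\delta R^{-2}\big(|V-W|^{-2}+R^{-\sigma}\big).
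$$
We integrate in $y$ using (2.1), and then in $w$ using (2.2). The conditional expectation of $|\xi|^{-2}\mathbf 1_{|\xi|<b}\mathbf 1_{R\le P<2R}$ is therefore at most
$$
CKQ^\delta R^{\sigma-2}\int_{|w|\le2R}\big(|V-w|^{-2}+R^{-\sigma}\big)dw\le CKQ^\delta\big(R^{\sigma-1}+R\big)\le CKQ^\delta R .
$$
The last inequality uses $\sigma\le2$. Since $\omega=0$ for $P\geq 2Q$, only the values $R\le2Q$ contribute. Summation over them gives
$$
\mathbb E\big[\omega|\xi|^{-2}\mathbf 1_{|\xi|<b}\big]\le CK\,\mathbb E\big[Q^{1+\delta}h(Q)\big]. \tag{4.5}
$$

*Step 3: far encounters.* We apply Lemma 4.2 to each pair of trajectories. Both $\omega$ and $\dot\omega$ vanish where $P>2Q$. Where $P\le2Q$, the bounds $|\dot Q|\le|\dot V|$ and $|\dot P|\le|\dot W|$ yield
$$
|\dot\omega|+\omega\frac{|\dot\alpha|}\alpha+\omega\frac{|\dot\beta|}\beta\le C_L\,h(Q)\,\frac{|\dot V|+|\dot W|}P .
$$
Furthermore,
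$$
\frac1\alpha=\frac{P^2}{KQ^\delta},\qquad\frac1{\sqrt{\alpha\beta}}=\frac{P^{2+\sigma/2}}{KQ^\delta}\le\frac{P^3}{KQ^\delta},\qquad\frac\iota\beta\le P^3 .
$$
The last bound holds because $\sigma=1$ when $\iota=1$. In the boundary terms and in the term containing $\iota$, we use $P^3\le2QP^2$. This gives
$$
\begin{aligned}
\int_0^t\frac{\omega\,\mathbf 1_{|\xi|\ge b}}{|\xi|^2}ds\le{}&\frac CK\sum_{s\in\{0,t\}}Q_sh(Q_s)P_s^2+C\int_0^tQh(Q)P^2ds\\
&+\frac{C_L}K\int_0^tQ^{-\delta}h(Q)P^2\big(|\dot V|+|\dot W|\big)\mathbf 1_{P\le2Q}\,ds .
\end{aligned}
$$
We take the expectation. In every term except the one with $\dot W$, independence and $\mathbb EP^2\le A$ remove the factor $P^2$. Together with (4.4) and (4.5), this proves (4.3). ∎

*Proof of Theorem 4.1.* We wish to absorb the last term of (4.3) into the left-hand side. For this, we first need to know that it is finite.

*Step 1.* Take $h\equiv1$, $K=1$ and $\delta=1$ in (4.3). On the event $P\le2Q$, we have $Q^{-1}P^2\le8Q^2P^{-1}$. Hence, by independence and (3.4),
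$$
\mathbb E\Big[Q^{-1}\big(|\dot V|+P^2|\dot W|\mathbf 1_{P\le2Q}\big)\Big]\le(1+8A)\,\mathbb E\big[Q^{-1}|\dot V|\big]\le C .
$$
The other terms on the right-hand side of (4.3) are controlled by $\mathbb EQ^2\le A$. Thus,
$$
\int_0^T\mathbb E\,\overline E\,ds\le C. \tag{4.6}
$$

*Step 2.* Now take $\delta=0$ and $h_n(r)\triangleq r/(1+r/n)$. This is a gauge of index $1$, and $h_n(r)\le\min\{r,n\}$. By (4.6), the quantity
$$
J_n\triangleq\int_0^T\mathbb E\big[h_n(Q)\overline E\big]ds
$$
is finite.

The function $h_n(r)/r^2$ is nonincreasing. So, for $P\le2Q$,
$$
\frac{h_n(P)}{P^2}\ge\frac{h_n(2Q)}{4Q^2}\ge\frac{h_n(Q)}{4Q^2}.
$$
Using independence and (3.4) again, we get
$$
\mathbb E\Big[h_n(Q)\big(|\dot V|+P^2|\dot W|\mathbf 1_{P\le2Q}\big)\Big]\le(1+4A)\,\mathbb E\big[h_n(Q)|\dot V|\big]\le C\,\mathbb E\big[h_n(Q)\overline E\big]+C .
$$
Therefore, (4.3) gives $J_n\le C_1K+C_1K^{-1}J_n$, where $C_1\geq1$ depends on neither $n$ nor $K$. The choice $K=2C_1$ yields $J_n\le4C_1^2$. By monotone convergence, $\int_0^T\mathbb E[Q\overline E]\,ds\le4C_1^2$, which is the assertion. ∎

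## 5. Conservation of energy

**Theorem 5.1.** *For every solution and every $t\in[0,T]$,*
$$
\mathcal H(f_t)=\mathcal H(f_0)+\int_0^t\!\!\int_\Omega v\cdot F\,f_s\,dx\,dv\,ds .
$$
*In particular, the energy is constant if $F=0$ or $F=v\times B$.*

Combining this with Proposition 3.4, we arrive at the following statement.

**Corollary 5.2.** *Let $F=0$ and $3\le q\le\infty$. Every nonnegative distributional solution of (3.1) such that $f\in L^\infty(0,T;L^1\cap L^q)$ and $|v|^2f\in L^\infty(0,T;L^1)$ has a representative in $C([0,T];L^1_{\rm loc})$. The total energy of this representative is constant on $[0,T]$.*

*Proof of Theorem 5.1.* Along almost every trajectory,
$$
\tfrac12|V_t|^2-\tfrac12|V_0|^2=\int_0^tV\cdot(E+F)\,ds .
$$
Theorem 4.1 and Hypothesis 3.2 allow us to apply Fubini's theorem. Thus,
$$
\tfrac12\mathbb E|V_t|^2-\tfrac12\mathbb E|V_0|^2=\int_0^t\mathbb E[V\cdot E]\,ds+\int_0^t\mathbb E[V\cdot F]\,ds. \tag{5.1}
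$$

For $\varepsilon\in(0,1/4)$, put $G_\varepsilon(x)\triangleq(1-\chi(|x|/\varepsilon))G(x)$. This function is bounded and $C^1$ with a bounded gradient. Moreover, $|\nabla G_\varepsilon|\le C|x|^{-2}$ uniformly in $\varepsilon$. We have
$$
\mathbb E\,G_\varepsilon(X_t-Y_t)-\mathbb E\,G_\varepsilon(X_0-Y_0)=\int_0^t\mathbb E\big[\nabla G_\varepsilon(X-Y)\cdot(V-W)\big]ds .
$$
Let $\varepsilon\to0$. The left-hand side converges by Lemma 3.5. On the right-hand side, the integrand is dominated by $C(|V|+|W|)|X-Y|^{-2}$, which is integrable by Theorem 4.1. Since $\nabla G$ is odd, we obtain
$$
\tfrac12\mathbb E\,G(X_t-Y_t)-\tfrac12\mathbb E\,G(X_0-Y_0)=\int_0^t\mathbb E\big[\nabla G(X-Y)\cdot V\big]ds=-\int_0^t\mathbb E[V\cdot E]\,ds .
$$
Adding this to (5.1) completes the proof. ∎

## 6. Propagation of the moment gauge functionals

For a gauge $g$, we define, as in [4],
$$
\mathcal V_g(f_t)\triangleq\int_\Omega a_t^2\,g(a_t)\,f_t\,dx\,dv=\mathbb E\big[Q_t^2g(Q_t)\big].
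$$

**Theorem 6.1.** *For every solution and every gauge $g$ of index $L$,*
$$
\sup_{t\in[0,T]}\mathcal V_g(f_t)+\int_0^T\!\!\int_\Omega a_t\,g(a_t)\,\overline E\,f_t\,dx\,dv\,dt\le C_L\,\mathcal V_g(f_0).
$$

The gauge $g(r)=r^{k-2}$ gives the polynomial moments.

**Corollary 6.2.** *For every solution and every $k\ge2$,*
$$
\sup_{t\in[0,T]}\int_\Omega\langle v\rangle^kf_t\le C_k\int_\Omega\big(\langle v\rangle^k+f_0^{k/\sigma}\big)f_0 ,
$$
*where $C_k$ depends only on $k$, $\gamma$, $C_F$, $A$ and $T$. In particular, if $f_0$ is bounded, each velocity moment of order $k\geq 2$ that is finite initially remains bounded on $[0,T]$.*

*Proof of Theorem 6.1.* We may assume that $g$ is bounded. The general case follows by applying the result to $g/(1+g/n)$ and letting $n\to\infty$.

Put $h(r)\triangleq rg(r)$ and
$$
y(t)\triangleq\mathbb E[Q_th(Q_t)],\qquad z(t)\triangleq\int_0^t\mathbb E\big[h(Q)\overline E\big]ds,\qquad I(t)\triangleq\mathbb E\big[Q_t|\dot V_t|\big].
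$$
The function $y$ is bounded. By Theorem 4.1 and (3.4), $z$ is finite and $\int_0^TI\,ds\le C$.

Since $0\le(rh)'\le(L+2)h$, the first bound in (3.4) gives
$$
y(t)\le y(0)+C_Lz(t)+C_L\int_0^ty\,ds. \tag{6.1}
$$
We apply Lemma 4.3 with $\delta=0$. From $P^2\mathbf 1_{P\le2Q}\le2QP$ and independence, we get
$$
\mathbb E\big[h(Q)P^2|\dot W|\mathbf 1_{P\le2Q}\big]\le2yI .
$$
Hence, for every $K\ge1$,
$$
z(t)\le C_L\int_0^t(K+I)\,y\,ds+\frac{C_L}K\big(y(0)+y(t)+z(t)\big).
$$
We substitute (6.1) into the right-hand side and fix $K$ so large that the terms with $z(t)$ are absorbed. This choice depends on $g$ only through $L$. We obtain
$$
z(t)\le C_Ly(0)+C_L\int_0^t(1+I)\,y\,ds .
$$
By (6.1), $y(t)$ obeys the same bound. Gronwall's inequality now gives $y(t)+z(t)\le C_Ly(0)$. ∎

With an adapted gauge, Theorem 6.1 shows that no energy escapes to infinite velocities along a sequence of solutions.

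**Theorem 6.3.** *Let $f^n$ be solutions of unit mass with external forces $F_n$ and common constants $\gamma$, $C_F$, $A$, $T$. Assume that $f_0^n\to f_0$ in $L^p$ and $\langle v\rangle^2f_0^n\to\langle v\rangle^2f_0$ in $L^1$. Let $t_n\in[0,T]$.*

*Then a subsequence of $f^n_{t_n}$ converges narrowly to a probability density $f_*$. Along every such subsequence, the kinetic and the potential energies converge to those of $f_*$. If $v\cdot F_n=0$ for all $n$, then $\mathcal H(f_*)=\mathcal H(f_0)$.*

*Proof.* The functions $(a^n_0)^2f_0^n=\langle v\rangle^2f_0^n+(f_0^n)^p$ converge in $L^1$. So they are tight and equi-integrable. For $R\ge2$,
$$
\{a_0^n>R\}\subset\{|v|>R/2\}\cup\{f_0^n>(R/2)^\sigma\},
$$
and the last set has measure at most $(R/2)^{-\sigma}$. Thus, the laws of $Q_0^n$ satisfy the assumption of Lemma 2.2.

Let $g$ be the gauge provided by that lemma. By Theorem 6.1,
$$
\sup_{n,t}\int_{|v|>R}|v|^2f^n_t\le\frac{C}{g(R)}\sup_n\mathcal V_g(f_0^n)\to0\quad\text{as }R\to\infty. \tag{6.2}
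$$
The position marginals are tight, because they are tight initially and $\mathbb E\int_0^T|V^n|\,ds\le T\sqrt A$. Prokhorov's theorem gives a narrowly convergent subsequence. The limit inherits the $L^p$ bound, so it has a density. Its position marginal inherits the $L^{7/5}$ bound.

The kinetic energies converge by (6.2). The potential energies computed with the bounded continuous kernel $G_\varepsilon$ converge as well. As in Lemma 3.5, they differ from the true potential energies by at most $C\varepsilon^{5/7}$, both along the sequence and in the limit. Hence the potential energies converge.

The same argument with $t_n=0$ gives $\mathcal H(f_0^n)\to\mathcal H(f_0)$. The last assertion now follows from Theorem 5.1. ∎

## 7. Velocity increments and uniqueness

In this section, $\mathbb X=\mathbb R^3$ and $F=0$. Pallard [15] bounded the velocity increments for the solutions that he constructed from data with a moment of order $k>2$. We obtain such a bound for every solution, under a weaker condition on the datum.

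**Theorem 7.1.** *Let $f_0$ be bounded, and let $\mathcal V_g(f_0)<\infty$ for a gauge $g$ such that*
$$
\int_1^\infty\frac{dr}{r\,g(r)}<\infty. \tag{7.1}
$$
*Then there is a constant $C_*$ such that $\int_0^T\overline E(s,X_s)\,ds\le C_*$ almost surely.*

**Corollary 7.2.** *If, in addition, $f_0\le C_0\langle v\rangle^{-\nu}$ for some $C_0>0$ and $\nu>3$, then there is at most one solution on $[0,T]$ with the initial datum $f_0$.*

*Proof of Theorem 7.1.* Here the constants may also depend on $f_0$ and $g$. By Proposition 3.6, $f_s(X_s,V_s)=f_0(X_0,V_0)$ almost surely. Hence $f_s\le\|f_0\|_{L^\infty}$ a.e., for every $s$.

By (4.6), the quantity $S\triangleq\int_0^T\overline E(s,X_s)\,ds$ is almost surely finite. Fix a trajectory $(X,V)$ that solves the equations of motion and has $S<\infty$. Denote by $\mathbb E'$ the expectation over the independent copy, so that $S=\int_0^T\mathbb E'|X-Y|^{-2}ds$. We use Lemma 4.2 with $\xi=X-Y$ and
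$$
\omega\equiv1,\qquad\alpha\triangleq\frac K{Pg(P)},\qquad\beta\triangleq\frac\alpha{P^2}.
$$

Put $\varphi(w)\triangleq\big(\langle w\rangle g(\langle w\rangle)\big)^{-1}$. Since $P\ge\langle W\rangle$, we have
$$
b\le K\varphi(W)\big(|V-W|^{-2}+|W|^{-2}\big).
$$
By (2.1), (2.2) and (7.1),
$$
\mathbb E'\big[|\xi|^{-2}\mathbf 1_{|\xi|<b}\big]\le8\pi K\|f_0\|_{L^\infty}\int\varphi(w)|w|^{-2}dw\le CK .
$$

For the far encounters, we note that
$$
\frac1{\sqrt{\alpha\beta}}=\frac{P^2g(P)}K,\qquad\frac{|\dot\alpha|}\alpha+\frac{|\dot\beta|}\beta\le C\,\frac{|\dot W|}P .
$$
Thus, Lemma 4.2 gives
$$
S\le CK+\frac CK\Big(\mathcal V_g(f_0)+\mathcal V_g(f_T)+\int_0^T\mathbb E'\big[Pg(P)\big(|\dot V|+|\dot W|\big)\big]ds\Big).
$$
Since $F=0$, we have $\int_0^T|\dot V|\,ds\le CS$. By Theorem 6.1, the expression in parentheses is therefore at most $C(1+S)$. The constants do not depend on the chosen trajectory or on $K$. Taking $K$ large, we obtain the claim. ∎

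*Proof of Corollary 7.2.* Let $f$ be any solution with the datum $f_0$. By Theorem 7.1, $|V_t-V_0|\le C$ almost surely. Hence, almost surely,
$$
f_t(X_t,V_t)=f_0(X_0,V_0)\le C\langle V_t\rangle^{-\nu}.
$$
It follows that $f_t\le C\langle v\rangle^{-\nu}$ a.e., and so $\rho\in L^\infty((0,T)\times\mathbb R^3)$. Moreover, Proposition 3.6 and (4.6) show that $f$ is a narrowly continuous distributional solution of (3.1).

Loeper's theorem [13] states that, for a given finite nonnegative initial measure and either sign of the interaction, the Vlasov–Poisson system in $\mathbb R^3$ has at most one such solution with $\rho\in L^\infty((0,T)\times\mathbb R^3)$. This gives the conclusion. ∎

## 8. An example

Let $\mathbb X=\mathbb R^3$, $F=0$ and $\lambda>1$. Consider the probability density
$$
f_0(x,v)=c_\lambda\,\mathbf 1_{|x|\le1}\,\langle v\rangle^{-5}\big(1+\ln\langle v\rangle\big)^{-\lambda}.
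$$
It is bounded and has finite kinetic energy, so it generates a bounded weak solution with bounded kinetic energy [3, 10]. All its moments of order $k>2$ are infinite. Thus, the moment assumptions of [11, 15, 19] fail. By Corollary 5.2, every weak solution of this kind conserves the energy.

If $\lambda>2$, then the gauge $g(r)=(1+\ln r)^{\lambda/2}$ satisfies (7.1), and $\mathcal V_g(f_0)<\infty$. In this case, Corollary 7.2 shows that the solution is unique.

## Appendix A. Distributional solutions

*Proof of Proposition 3.4.* For every $R>0$, Hölder's inequality gives
$$
\rho_t(x)\le CR^2\|f_t(x,\cdot)\|_{L^3}+R^{-2}\int|v|^2f_t(x,v)\,dv .
$$
Optimizing in $R$, we find that $\rho\in L^\infty(0,T;L^{3/2})$. By the Calderón–Zygmund inequality, $E\in L^\infty(0,T;W^{1,3/2}_{\rm loc})$. Thus, the divergence-free field $Z\triangleq(v,E+F)$ belongs to $L^1(0,T;W^{1,3/2}_{\rm loc})\cap L^\infty(0,T;L^{3/2}_{\rm loc})$.

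Let $f^\varepsilon$ be the mollification of $f$ in $(x,v)$. The commutator lemma [9, Lemma II.1] applies to a field in $L^1(0,T;W^{1,3/2}_{\rm loc})$ and a solution in $L^\infty(0,T;L^3_{\rm loc})$, because the two exponents are conjugate. It gives
$$
R^\varepsilon\triangleq\partial_tf^\varepsilon+Z\cdot\nabla f^\varepsilon\to0\quad\text{in }L^1(0,T;L^1_{\rm loc}).
$$
Multiplying by $\psi'(f^\varepsilon)$ and passing to the limit, we obtain (3.3).

Next, let $D\triangleq|f^\varepsilon-f^{\varepsilon'}|$, and let $\phi\in C_c^\infty(\Omega)$ be nonnegative. The chain rule yields
$$
\sup_{t\in[0,T]}\int_\Omega\phi D_t\le\int_0^T\!\!\int_\Omega\Big[\big(T^{-1}\phi+|Z||\nabla\phi|\big)D+\phi\,|R^\varepsilon-R^{\varepsilon'}|\Big].
$$
Since $D\to0$ in $L^1(0,T;L^3)$, the right-hand side vanishes as $\varepsilon,\varepsilon'\to0$. So $f$ has a representative in $C([0,T];L^1_{\rm loc})$. The bound on $\int a_t^2f_t$ holds for a.e. $t$ by assumption. Fatou's lemma extends it to all $t$. ∎

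## Appendix B. Construction of the trajectories

*Proof of Proposition 3.6.* Let $\mu_t$ be the push-forward of $f_t\,dx\,dv$ under the map
$$
(x,v)\mapsto\big(x,v,f_t(x,v)^{1/\sigma}\big)\in\Omega\times\mathbb R .
$$
We denote the last coordinate by $\ell$. The measure $\mu_t$ is concentrated on $\{\ell>0\}$. Put $Z\triangleq(v,E+F,0)$ and $a\triangleq(1+|v|^2+\ell^2)^{1/2}$. By Lemma 3.5 and Hypothesis 3.2,
$$
\sup_{t\in[0,T]}\int\frac{|Z|}a\,d\mu_t\le C. \tag{B.1}
$$

Take $\phi\in C_c^\infty(\Omega)$ and $\eta\in C_c^\infty((0,\infty))$, and put $\Psi\triangleq\phi(x,v)\eta(\ell)$. We use (3.3) with $\psi(r)=r\,\eta(r^{1/\sigma})$. Since $f\in C([0,T];L^1_{\rm loc})$, we get, for all $t$,
$$
\int\Psi\,d\mu_t-\int\Psi\,d\mu_0=\int_0^t\!\!\int Z\cdot\nabla\Psi\,d\mu_s\,ds. \tag{B.2}
$$
No derivative of $\eta$ appears here. By (B.1) and dominated convergence, (B.2) holds for all $\eta\in C_c^\infty(\mathbb R)$. By the density of sums of products, it holds for all $\Psi\in C_c^1(\Omega\times\mathbb R)$.

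Now let $\Psi_R\triangleq\chi(|x|/R)\chi(|v|/R)\chi(|\ell|/R)$ with $R\geq 1$. We have $|Z\cdot\nabla\Psi_R|\le C|Z|/a$, and $\nabla\Psi_R\to0$ pointwise as $R\to\infty$. Thus, (B.1) and (B.2) show that the mass of $\mu_t$ is constant. Together with (B.2), this makes $t\mapsto\mu_t$ narrowly continuous.

If the mass equals $1$, then (B.1) allows us to apply Proposition 2.3. The last component of the resulting curve is constant in time, and we call it $\Lambda$. Both properties follow from the definitions of $Z$ and $\mu_t$. ∎

## Appendix C. The adapted gauge

*Proof of Lemma 2.2.* For $R\geq1$, we split the following integral at $r=R^{1/4}$:
$$
\int\frac{r^3}{r+R}\,m_n(dr)\le R^{-1/4}+\int_{r>R^{1/4}}r^2m_n(dr).
$$
The right-hand side tends to zero as $R\to\infty$, uniformly in $n$. Choose $R_j\ge2^j$ such that it is at most $2^{-j}$ for $R=R_j$ and all $n$. Put
$$
g(r)\triangleq\sum_{j=1}^\infty\frac r{r+R_j}.
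$$
This series and the series of derivatives converge locally uniformly. Each term is a gauge of index $1$ that tends to $1$ at infinity. Therefore, $g$ is a gauge of index $1$ that tends to infinity. Finally, $\int r^2g(r)\,m_n(dr)\le\sum_j2^{-j}=1$ for every $n$. ∎
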